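\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\XX}{\mathbf{X}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Word Measures on $p$-Groups: Amit's Conjecture Is False}
\author{Claude}
\date{Autonomous unpublished manuscript}

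\begin{document}
\maketitle

\begin{abstract}
Substituting independent uniform elements of a finite group $G$ into a word $w$ defines a probability measure $\mu_w$ on $G$. Amit conjectured that $\mu_w(1)\ge 1/|G|$ whenever $G$ is nilpotent. We disprove this for $p$-groups, for every prime $p$, and show that it fails by almost as much as possible. There are arbitrarily large $p$-groups $G$ and words $w$ with
\[ \mu_w(1)\le \exp\left(-|G|^{1/(\log\log|G|)^{12}}\right), \]
whereas $\mu_w(1)\ge p^{-|G|}$ always holds by a theorem of Nikolov and Segal. We also determine the smallest non-zero value of a word measure on $p$-groups of a given size, up to a constant in the second exponent. For groups of exponent $p$ and order at most $p^N$, with $p>N$, we show that the smallest value of $\mu_w(1)$ is $p^{-\Theta(N^2)}$. The main tool is a conjugation-equivariant version of the Arkhipov--Karatsuba construction of $p$-adic forms without zeros.
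\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is word measures on finite $p$-groups. Our main goal is to find out how little mass such a measure can give to the identity.

\subsection*{Word measures on nilpotent groups}

Let $w$ be an element of the free group $F_r$, and let $G$ be a finite group. The \textbf{$w$-measure} on $G$ is
\[ \mu_w^G(g)=\frac{|\{(g_1,\ldots,g_r)\in G^r: w(g_1,\ldots,g_r)=g\}|}{|G|^r}. \]
Its Fourier coefficients are the expectations $\EX_w[\phi]$ of the irreducible characters $\phi\in\hat G$, and
\[ \mu_w^G(1)=\frac1{|G|}\sum_{\phi\in\hat G}\phi(1)\,\EX_w[\phi]. \]

In \cite{Sho23}, Shomroni estimated such coefficients on wreath products and iterated wreath products, using invariants $\pi_\phi(w)$ that record when they vanish. For $p$-groups he proved that $\pi_\phi\ge\pi_{C_p}$ for every non-trivial $\phi$. This rests on a criterion of Cocke and Ho \cite{CH19} for a word measure on a nilpotent group to be uniform. The basic conjecture about the non-uniform measures is due to Amit (see \cite{Abe06,NS07,Lev11}).

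\begin{conjecture}[Amit]\label{conj_amit}
If $G$ is a finite nilpotent group, then $\mu_w^G(1)\ge 1/|G|$ for every word $w$. Equivalently, $\sum_{\phi\ne\mathbf 1}\phi(1)\,\EX_w[\phi]\ge0$.
\end{conjecture}

\begin{example}[cf.\ \cite{Lev11}]\label{ex_wreath}
Let $G=A\rtimes H$ with $A$ abelian. Given a solution of $w=1$ in $H^r$, its lifts that solve $w=1$ in $G$ form the kernel of a homomorphism $A^r\to A$. Hence $\mu_w^G(1)\ge\mu_w^H(1)/|A|$. By induction, Conjecture~\ref{conj_amit} holds for the iterated wreath products $C_p\wr\cdots\wr C_p$, in which every finite $p$-group embeds.
\end{example}

The conjecture was proved for groups of class $2$ by Levy \cite{Lev11} and by I\~niguez and Sangroniz \cite{IS17}. Ashurst \cite{Ash12} asked whether every non-zero value $\mu_w^G(g)$ is at least $1/|G|$. This stronger statement, the Amit--Ashurst conjecture, holds for groups of class $2$ and odd order \cite{CIT20}. The best general bound we know of is exponentially weaker than the conjectured one.

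\begin{theorem}[Nikolov--Segal \cite{NS07}]\label{thm_NS}
If $G$ is a finite $p$-group and $\mu_w^G(g)\ne0$, then $\mu_w^G(g)\ge p^{-|G|}$.
\end{theorem}

\subsection*{Statement of the Main Result}

We show that the truth is close to Theorem~\ref{thm_NS} and far from Conjecture~\ref{conj_amit}. We are not aware of an earlier counterexample to either of the two conjectures.

\begin{theorem}[Main Result]\label{thm_main}
Let $p$ be a prime. There are a $p$-adic analytic pro-$p$ group $\GG$, finite quotients $G_n$ of $\GG$ with $\log|G_n|=\Theta(n)$, and constants $C,\delta>0$, with the following property. If $D\ge16$ and $n\ge C\log D\,(\log\log D)^{11}$, then some word $w\in F_{3D}$ satisfies
\[ \mu_w^{G_n}(1)\le \exp(-\delta D). \]
In particular, for every large $n$ there is a word $w$ with
\[ \mu_w^{G_n}(1)\le\exp\left(-|G_n|^{1/(\log\log|G_n|)^{12}}\right). \]
\end{theorem}

So Conjecture~\ref{conj_amit} cannot be repaired by replacing $1/|G|$ with $|G|^{-A}$, or even with $\exp(-(\log|G|)^A)$, for any constant $A$. The theorem is also nearly optimal in terms of the number of letters. Every $w\in F_r$ satisfies $\mu_w^G(1)\ge|G|^{-r}$, because of the solution $(1,\ldots,1)$. Taking $D=\lfloor r/3\rfloor$ and the least admissible $n$ gives the following.

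\begin{corollary}
For every prime $p$ and every large $r$, there are a finite $p$-group $G$ and a word $w\in F_r$ with $\mu_w^G(1)\le|G|^{-r/(\log r)^{1+o(1)}}$.
\end{corollary}

\subsection*{Additional Results}

\subsubsection*{Arbitrary Fibers}

If we may choose the element $g$, then Theorem~\ref{thm_NS} is optimal up to the power of $|G|$.

\begin{theorem}\label{thm_fibers}
Let $G_n$ be the groups of Theorem~\ref{thm_main}. There is $\varepsilon>0$ such that for every large $n$, some word $w$ and some $g\in G_n$ satisfy
\[ 0<\mu_w^{G_n}(g)\le\exp\left(-|G_n|^{\varepsilon}\right). \]
\end{theorem}

\subsubsection*{Groups of Exponent $p$}

In the theorems above $p$ is fixed, and the exponent of the group grows. Conjecture~\ref{conj_amit} also fails at the other extreme, where $p$ is large compared with $\log_p|G|$ and $G$ has exponent $p$. Here the counterexamples are elementary, and their order of magnitude is optimal.

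\begin{theorem}\label{thm_exponent_p}
Let $p$ be a prime.
\begin{enumerate}
\item For every $k\ge2$ there are a group $H$ of order $p^{36k-16}$ and class at most $6k-2$, and a word $w$, with
\[ \mu_w^H(1)=\left(p^{-1}+p^{-2}-p^{-3}\right)^{k(5k-1)/2}\le p^{-k(5k-1)/3}. \]
This is less than $1/|H|$ for $k\ge22$. If $p>6k-2$, then $H$ has exponent $p$.
\item If $G$ has exponent $p$ and order $p^N$, with $N<p$, then $\mu_w^G(1)\ge p^{-N(N+1)/2}$ for every word $w$.
\end{enumerate}
\end{theorem}

\subsection*{Motivation}

\textbf{Prescribing the Solutions of a Word: }
Ab\'ert \cite{Abe06} showed that on a finite non-abelian simple group there are words, in any number of letters, whose solutions are exactly the non-generating tuples. So on such groups $\mu_w(1)$ can be arbitrarily small. On a fixed $p$-group, Theorem~\ref{thm_NS} forbids words of this kind once the number of letters is large. Our results measure how large it must be. The words that we construct are non-trivial as soon as one of $D$ independent blocks of letters falls into a fixed set, and $D$ can be as large as $\exp\big((\log|G|)^{1-o(1)}\big)$.

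\medskip
\noindent\textbf{Forms Without Zeros: }
Artin conjectured that a $p$-adic form of degree $d$ in more than $d^2$ variables has a non-trivial zero. Terjanian \cite{Ter66} disproved this. Arkhipov and Karatsuba \cite{AK81} then found forms without zeros in almost exponentially many variables; see also \cite{LM83,Bro84}. We borrow two ideas from these works: the use of power sums (Lemma~\ref{lemma_power_sums}), and the recursion that repeatedly replaces $D$ variables by a power of $\log D$ variables.

A word has two constraints that a form does not have. It contains no constants, and it commutes with conjugation. Multiplying a form without zeros by a single random vector does not help, since that vector is zero too often. We therefore need a \emph{vector-valued, equivariant} polynomial without zeros. Its construction, in the ``compression lemma'', is the main new step.

\subsection*{Overview of the paper}

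\begin{enumerate}
\item[Sec~\ref{sec_prelim}:] We show that a large class of equivariant polynomials can be imitated by words, and we define the group $\GG$.
\item[Sec~\ref{sec_compression}:] We prove the compression lemma (Lemma~\ref{lemma_compression}).
\item[Sec~\ref{sec_proofs}:] We deduce Theorems~\ref{thm_main} and~\ref{thm_fibers}.
\item[Sec~\ref{sec_exponent_p}:] We prove Theorem~\ref{thm_exponent_p}. This section is independent of the others, and is the quickest route to a counterexample.
\item[App~\ref{sec_open}:] We list what remains open.
\end{enumerate}

\section{Lie Polynomials, Words, and the Group $\GG$}\label{sec_prelim}

In Sections~\ref{sec_prelim}--\ref{sec_proofs} the prime $p$ is fixed, and implied constants may depend on it. Let $K$ be the unramified extension of $\Q_p$ of degree $7$. Let $\OO$ be its ring of integers, $q=p^7$ the size of its residue field, and $v$ its valuation, with $v(p)=1$. The valuation of a vector or a matrix is the least valuation of an entry. We often use that $v(i!)\le i-1$ for $i\ge1$.

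Our convention for group commutators is $[x,y]=xyx^{-1}y^{-1}$. An \textbf{integer Lie polynomial} is a $\Z$-linear combination of iterated Lie brackets of the variables.

\begin{lemma}[From Lie Polynomials to Words]\label{lemma_lie_to_word}
Let $f$ be an integer Lie polynomial in $r$ variables, and let $J\ge1$. There is $w\in F_r$ such that for all $X_1,\ldots,X_r\in p^4M_3(\OO)$,
\[ w(\exp X_1,\ldots,\exp X_r)\equiv I+p^{5J}f(X_1,\ldots,X_r)\pmod{p^{6J}}. \]
\end{lemma}

\begin{proof}
Multiplying and inverting such words adds and negates the polynomials. So we may assume that $f$ is a single bracket, of degree $c$. Let $u\in F_r$ be the corresponding iterated commutator. In non-commuting formal variables,
\[ \log u(\exp X_1,\ldots,\exp X_r)=\sum_{j\ge c}u_j(X), \]
where $u_j$ is homogeneous of degree $j$ and $u_c=f$. The series $\exp(\pm pX_i)$ lie in $1+p\Z_{(p)}\langle\langle X\rangle\rangle$, and the logarithm of a product of such series has coefficients in $\Z_{(p)}$. Hence $p^ju_j$ has coefficients in $\Z_{(p)}$. For $X_i\in p^4M_3(\OO)$ all these series converge, and $v(u_j(X))\ge3j$.

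For $0\le i<J$, put $\tau_i=1+pi$ and
\[ \beta_i=\tau_i^{-c}\prod_{i'\ne i}\frac{\tau_{i'}}{\tau_{i'}-\tau_i}. \]
By Lagrange interpolation, $\sum_i\beta_i\tau_i^j$ is $1$ for $j=c$, and is $0$ for $c<j<c+J$. The denominator of the product is $\pm p^{J-1}i!\,(J-1-i)!$, so $v(\beta_i)\ge-2J$. Choose integers $n_i\equiv p^{5J}\beta_i\pmod{p^{6J}}$, so that $v(n_i)\ge3J$, and let
\[ w=\prod_{i=0}^{J-1}u(x_1^{\tau_i},\ldots,x_r^{\tau_i})^{n_i}. \]
The value of the $i$-th factor is $\exp Z_i$, where $Z_i=n_i\sum_j\tau_i^ju_j(X)$ has valuation at least $3J+3$. So the value of $w$ is congruent to $I+\sum_iZ_i$ modulo $p^{6J}$. Modulo $p^{6J}$, the terms with $j<c+J$ add up to $p^{5J}f(X)$, and the other terms vanish.
\end{proof}

\subsection*{Dot-cross expressions}

Equip $K^3$ with the usual bilinear dot product $\langle\cdot,\cdot\rangle$ and the cross product. For $X\in K^3$, let $\widehat X$ be the matrix of $Y\mapsto X\times Y$. Then $[\widehat X,\widehat Y]=\widehat{X\times Y}$ and $v(\widehat X)=v(X)$.

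\begin{definition}
A \textbf{dot-cross expression} in vectors $X_1,\ldots,X_r\in K^3$ is a sum
\[ f=\sum_{i,j}f_{ij}\cdot(X_i\times X_j), \]
where each $f_{ij}$ is a polynomial over $\Q$ in the dot products of $X_1,\ldots,X_r$. It has \textbf{complexity} at most $d$ if every $f_{ij}$ has degree at most $d$ and coefficients in $p^{-d}\Z_{(p)}$.
\end{definition}

The dot product of two dot-cross expressions is a polynomial in the dot products of the variables, by the identity
\begin{equation}\label{eq_lagrange}
\langle a\times b,c\times d\rangle=\langle a,c\rangle\langle b,d\rangle-\langle a,d\rangle\langle b,c\rangle.
\end{equation}

\begin{proposition}\label{prop_expression_to_word}
Fix an integer $N\ge4$. Let $f$ be a dot-cross expression in $r$ variables, of complexity at most $d$, and let $k\ge1$. There are a word $w\in F_r$ and a non-zero integer $\kappa$ with $v(\kappa)=O_N(d+k)$, such that for all $X_1,\ldots,X_r\in\OO^3$,
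\[ w\big(\exp p^N\widehat X_1,\ldots,\exp p^N\widehat X_r\big)\equiv I+\kappa\,\widehat{f(X)}\pmod{p^{v(\kappa)+k}}. \]
The implied constant does not depend on $r$.
\end{proposition}

\begin{proof}
For vectors $a,y,z$ we have $(a\times y)\times(a\times z)=\langle a,y\times z\rangle a$ and $a\times(a\times y)=\langle a,y\rangle a-\langle a,a\rangle y$. Therefore
\[ \langle a,a\rangle\,(y\times z)=(a\times y)\times(a\times z)-a\times(a\times(y\times z)). \]
By polarization, $2\langle a,b\rangle(y\times z)$ is an integer Lie polynomial in $a,b,y,z$. So multiplication by $2\langle X_i,X_j\rangle$ preserves the set of functions given by integer Lie polynomials without linear terms.

Clearing denominators and rescaling the variables, we get a non-zero integer $\kappa_0$ with $v(\kappa_0)=O_N(d+1)$, such that $\kappa_0\widehat{f(X)}$ is an integer Lie polynomial in the matrices $p^N\widehat X_i$. Apply Lemma~\ref{lemma_lie_to_word} with $J=v(\kappa_0)+k$, and put $\kappa=p^{5J}\kappa_0$. Then $v(\kappa)+k=6J$.
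\end{proof}

\subsection*{A lattice without symmetries}

We now choose a $\Z_p$-lattice in $K^3$ in which a certain triple of vectors can be recognized, approximately and up to sign, from its dot products. This is the reason for working over $K$ rather than $\Q_p$. We view a triple of vectors as the matrix $\XX\in M_3(K)$ with these columns, so its Gram matrix is $\XX^T\XX$.

\begin{lemma}\label{lemma_rigid}
There is $\XX_0\in I+pM_3(\OO)$ whose Gram matrix $Q_0$ has the following property. If $A\in M_3(\Q_p)$ and $\sigma\in\Gal(K/\Q_p)$ satisfy $A^TQ_0A=\sigma(Q_0)$, then $\sigma=1$ and $A=\pm I$.
\end{lemma}

\begin{proof}
Let $\theta_1,\ldots,\theta_7\in\OO$ be a normal basis of $K/\Q_p$, and put
\[ Q_0=I+p^3\begin{pmatrix}\theta_1&\theta_4&\theta_5\\ \theta_4&\theta_2&\theta_6\\ \theta_5&\theta_6&\theta_3\end{pmatrix}. \]
Since $\binom{1/2}{i}\in4^{-i}\Z$, the binomial series gives a symmetric square root $\XX_0\in I+pM_3(\OO)$ of $Q_0$.

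The element $1$ is a non-zero multiple of $\theta_1+\cdots+\theta_7$, so $1,\theta_1,\ldots,\theta_6$ are linearly independent over $\Q_p$. Hence the six entries of $Q_0$ on or above the diagonal are linearly independent. They span a hyperplane $W\subset K$ that contains $\theta_4$.

If $A^TQ_0A=\sigma(Q_0)$, then $\sigma(W)\subseteq W$. A non-trivial $\sigma$ generates the Galois group, so $W$ would contain all the $\theta_i$. Thus $\sigma=1$. By the independence of the entries, $A^TSA=S$ for every symmetric $S\in M_3(\Q_p)$. Taking $S=yy^T$, we get $A^Ty=\pm y$ for every $y\in\Q_p^3$, and so $A=\pm I$.
\end{proof}

\begin{proposition}[The Detector]\label{prop_detector}
There are
\begin{itemize}
\item an open $\Z_p$-submodule $\Lambda\subseteq\OO^3$,
\item a non-empty, proper, open and closed subset of $\Lambda^3$, whose elements we call \textbf{active} triples,
\item a polynomial $\lambda(\XX)$ over $\Q$ in the entries of $\XX^T\XX$, and a $3\times3$ matrix $M(\XX)$ whose columns are dot-cross expressions in the columns of $\XX$,
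\end{itemize}
such that for every $\XX\in\Lambda^3$, modulo $p^6$,
\[ \big(\lambda(\XX),M(\XX)\big)\equiv\begin{cases}(1,I)&\text{if $\XX$ is active},\\ (0,0)&\text{otherwise}.\end{cases} \]
\end{proposition}

\begin{proof}
Let $\Sym(\OO)$ be the set of symmetric matrices in $M_3(\OO)$. For a large integer $h\ge6$, put
\[ \Lambda=\XX_0\Z_p^3+p^h\OO^3,\qquad \mathcal B=Q_0+p^h\Sym(\OO). \]
Call $\XX\in\Lambda^3$ active if $\XX^T\XX\in\mathcal B$. Then $\XX_0$ is active and $0$ is not.

Every $\XX\in\Lambda^3$ is congruent modulo $p^h$ to $\XX_0A$ for some $A\in M_3(\Z_p)$. By Lemma~\ref{lemma_rigid} and the compactness of $M_3(\Z_p)$, the following hold for large $h$:
\begin{enumerate}
\item[(i)] the seven Galois conjugates $\sigma(\mathcal B)$ are disjoint;
\item[(ii)] if $\XX\in\Lambda^3$ and $\XX^T\XX\in\sigma(\mathcal B)$, then $\sigma=1$ and $\XX\equiv\pm\XX_0\pmod{p^6}$.
\end{enumerate}

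Let $\cof(\XX)$ be the matrix with columns $X_2\times X_3$, $X_3\times X_1$, $X_1\times X_2$. Then $\cof(-\XX)=\cof(\XX)$, and $R_0=\cof(\XX_0)^{-1}$ lies in $M_3(\OO)$. Consider the function on $\Sym(\OO)$ that equals $(1,\sigma(R_0))$ on each $\sigma(\mathcal B)$, and $(0,0)$ elsewhere. It is continuous and Galois-equivariant.

Polynomials over $K$ are uniformly dense in the continuous $K$-valued functions on $\Sym(\OO)$, by the non-archimedean Stone--Weierstrass theorem \cite{Kap50}. Approximate our function modulo $p^7$, and average the coefficients over the Galois group. By equivariance, this gives an approximation modulo $p^6$ with coefficients in $\Q_p$. A small perturbation makes the coefficients rational. Call the result $(\lambda,R)$, evaluate it at $\XX^T\XX$, and set $M(\XX)=\cof(\XX)\,R(\XX^T\XX)$. The congruences follow from (ii).
\end{proof}

\begin{definition}[$\GG$ and $G_n$]\label{def_G}
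Keep $\Lambda$ and $h$ as above, and put $N=h+4$ and $\mathfrak L=p^N\widehat\Lambda$. Then $[\mathfrak L,\mathfrak L]\subseteq p^4\mathfrak L$. By the Campbell--Hausdorff formula (see \cite[Chapter 9]{DDMS99}),
\[ \GG=\exp\mathfrak L\subseteq I+p^4M_3(\OO) \]
is a $p$-adic analytic pro-$p$ group. Let $G_n$ be its image in $\mathrm{GL}_3(\OO/p^n)$.
\end{definition}

We have $|G_n|\le p^{63n}$, and a fixed non-trivial element of $\GG$ has order $p^{n-O(1)}$ in $G_n$. So $\log|G_n|=\Theta(n)$.

We identify $\Lambda$ with $\GG$ by the homeomorphism $X\mapsto\exp p^N\widehat X$. Let $\delta$ be the Haar probability that a triple of elements of $\GG$ is active. Both the active and the inactive triples form non-empty open sets, so $0<\delta<1$.

\section{The Compression Lemma}\label{sec_compression}

Apply the detector to $D$ triples, of which at least one is active. We get $D$ matrices, each close to $I$ or to $0$. We want to combine them into a single matrix whose valuation is small, using an equivariant polynomial of small degree. Their sum will not do, since it may cancel. Instead, we replace them by a much shorter list with the same properties.

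\begin{definition}[Signals]
A \textbf{signal} of size $D$ is a list $(\lambda_j,M_j)_{j=1}^D$ with $\lambda_j\in K$ and $M_j\in M_3(K)$, where the $\lambda_j$ are not all zero. Its \textbf{level} is $a=\min_jv(\lambda_j)$. It is \textbf{$s$-coherent} if
\[ v(M_j-\lambda_jI)\ge a+s\qquad\text{for every }j. \]
\end{definition}

\begin{definition}[Covariants]
An \textbf{invariant} is a polynomial over $\Z$ in the $\lambda_j$ and in the entries of the matrices $M_{j'}^TM_j$. A \textbf{covariant} is a sum $\sum_jc_jM_j$ in which the $c_j$ are invariants. A \textbf{covariant map of degree $d$} is a finite list of pairs $(\lambda',M')$, where $\lambda'$ is an invariant and $M'$ is a covariant, all homogeneous of degree $d$ in the entries of the signal.
\end{definition}

Covariant maps are closed under composition, and their degrees multiply. Multiplying a signal by $p^a$ multiplies its image by $p^{da}$, so it is enough to understand signals of level $0$.

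\begin{lemma}[The Compression Lemma]\label{lemma_compression}
Let $s\ge4$, $m\ge1$ and $D<p^m$. There is a covariant map of degree $O_s(m)$ that sends every $s$-coherent signal of size $D$ and level $0$ to an $(s-2)$-coherent signal of size $O(m^{10})$ and level $O_s(m)$.
\end{lemma}

Before proving it we record the fact about power sums that we need. It is a variant of the lemmas behind \cite{AK81,LM83}.

\begin{lemma}[Power Sums]\label{lemma_power_sums}
Let $U$ be a set with $0<|U|<p^m$, and let $y_j\in1+p^3\OO$ for $j\in U$. Then fewer than $m$ integers $i\in[m,3m]$ satisfy $\sum_{j\in U}y_j^i\equiv0\pmod{p^{3m}}$.
\end{lemma}

\begin{proof}
The polynomial
\[ P(T)=\sum_{j\in U}\sum_{t<m}\binom Tt(y_j-1)^t \]
has degree less than $m$. It satisfies $P(0)=|U|$, and $P(i)\equiv\sum_jy_j^i\pmod{p^{3m}}$ for all integers $i\ge0$. Suppose that $v(P(i))\ge3m$ for all $i$ in a set $\mathcal I\subseteq[m,3m]$ of $m$ integers. By Lagrange interpolation,
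\[ |U|=\sum_{i\in\mathcal I}P(i)\prod_{i'\in\mathcal I\setminus\{i\}}\frac{i'}{i'-i}. \]
The $i$-th denominator divides $(i-m)!\,(3m-i)!$, so it has valuation at most $2m$. Thus $p^m$ divides $|U|$, a contradiction.
\end{proof}

The next proof uses the multiplicativity of the Gauss norm for a convolution that is close to being commutative. The same principle underlies the multiplicative norms on distribution algebras of $p$-adic groups \cite{Laz65,ST03}. We prove what we need directly.

\begin{proof}[Proof of Lemma~\ref{lemma_compression}]
\emph{The map.} Fix a multiple $b$ of $(q-1)p^2$ with $b\ge7s+6$. Every unit $\lambda\in\OO$ satisfies $\lambda^b\equiv1\pmod{p^3}$. The output is indexed by pairs $(i,\gamma)$, where $m\le i<2m$, and $\gamma$ is a $3\times3$ array of non-negative integers with sum $|\gamma|\le6m$. There are $O(m^{10})$ such pairs. Write
\[ E=bi,\qquad E'=b(4m-i),\qquad Y_{j'j}=p^{-s}\left(\frac{M_{j'}^TM_j}{\lambda_{j'}\lambda_j}-I\right). \]
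Using multi-index notation for monomials in the entries of a matrix, define
\begin{align*}
\lambda_{i,\gamma}&=\frac{p^{2|\gamma|}}{\gamma!}\sum_{j,j'=1}^D\lambda_j^{E}\,\lambda_{j'}^{E'}\,Y_{j'j}^\gamma,\\
M_{i,\gamma}&=\frac{p^{2|\gamma|}}{\gamma!}\sum_{j,j'=1}^D\lambda_j^{E-1}\,\lambda_{j'}^{E'}\,Y_{j'j}^\gamma\,M_j.
\end{align*}
Since $E,E'\ge bm>6m$, these are polynomials. They are homogeneous of degree $4bm$, with coefficients in $p^{-6sm}\Z_{(p)}$. Multiplying all of them by a suitable integer of valuation $6sm$ gives a covariant map. It therefore suffices to show that, for an $s$-coherent input of level $0$, the list $(\lambda_{i,\gamma},M_{i,\gamma})$ is an $(s-2)$-coherent signal of level less than $6m$.

\medskip\noindent\emph{Discarding the non-units.} Let $U=\{j:v(\lambda_j)=0\}$, which is non-empty. If $j\notin U$, then $\lambda_j$ and $M_j$ are divisible by $p$. The $(j,j')$ term in each formula is bihomogeneous of degrees $E$ and $E'$ in $(\lambda_j,M_j)$ and $(\lambda_{j'},M_{j'})$. So unless $j,j'\in U$, it has valuation at least
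\[ bm-6sm\ge6m+s. \]
Such terms do not affect what we have to show. From now on all sums run over $j,j'\in U$.

For $j\in U$ write $M_j=\lambda_j(I+p^sX_j)$, with $X_j\in M_3(\OO)$. Then
\begin{equation}\label{eq_Y}
Y_{j'j}=X_j+X_{j'}^T+p^sX_{j'}^TX_j.
\end{equation}

\medskip\noindent\emph{Generating functions.} Let $\xi$ be a $3\times3$ array of variables, and write $\xi\cdot X$ for the sum of the entrywise products. We work with power series in $\xi$ over $K$ whose coefficients tend to $0$. Let $\nu(\cdot)$ be the least valuation of a coefficient. By Gauss's lemma $\nu$ is additive on products, and partial derivatives do not decrease $\nu$.

Fix $i$. For a monomial $\mathsf h$ in the entries of a matrix, put
\[ L[\mathsf h]=\sum_{j\in U}\lambda_j^E\,\mathsf h(X_j)\exp(p^2\,\xi\cdot X_j),\qquad
L'[\mathsf h]=\sum_{j'\in U}\lambda_{j'}^{E'}\,\mathsf h(X_{j'}^T)\exp(p^2\,\xi\cdot X_{j'}^T). \]
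We have $L[\mathsf h]=\mathsf h(p^{-2}\partial_\xi)L[1]$, and likewise for $L'$. So, with $\nu_i=\nu(L[1])+\nu(L'[1])$,
\begin{equation}\label{eq_derivative}
\nu\big(L[\mathsf h]\,L'[\mathsf h']\big)\ge\nu_i-2\deg\mathsf h-2\deg\mathsf h'.
\end{equation}

The number $\lambda_{i,\gamma}$ is the coefficient of $\xi^\gamma$ in
\[ \Sigma_i=\sum_{j,j'\in U}\lambda_j^E\lambda_{j'}^{E'}\exp(p^2\,\xi\cdot Y_{j'j}). \]
Substitute \eqref{eq_Y}, and expand the exponential of its last term:
\[ \Sigma_i=\sum_{t\ge0}\frac{p^{(s+2)t}}{t!}\sum_{j,j'\in U}\lambda_j^E\lambda_{j'}^{E'}\,\big(\xi\cdot X_{j'}^TX_j\big)^t\exp(p^2\,\xi\cdot X_j)\exp(p^2\,\xi\cdot X_{j'}^T). \]
The inner sum is a $\Z[\xi]$-linear combination of products $L[\mathsf h]L'[\mathsf h']$ with $\deg\mathsf h=\deg\mathsf h'=t$. By \eqref{eq_derivative}, the value of $\nu$ on the $t$-th term is at least
\[ (s+2)t-t+\nu_i-4t=\nu_i+(s-3)t. \]
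The term with $t=0$ is $L[1]L'[1]$. Since $s\ge4$, we conclude that
\begin{equation}\label{eq_sigma}
\nu(\Sigma_i)=\nu_i.
\end{equation}

The generating function of $M_{i,\gamma}-\lambda_{i,\gamma}I$ is obtained from that of $\lambda_{i,\gamma}$ by inserting the factor $p^sX_j$ in each summand. In the calculation above this raises $\deg\mathsf h$ by one. Hence
\begin{equation}\label{eq_coherent}
v(M_{i,\gamma}-\lambda_{i,\gamma}I)\ge\nu_i+s-2.
\end{equation}

\medskip\noindent\emph{The level.} Let $a=\min_i\nu_i$. The $m$ pairs $\{i,4m-i\}$ are disjoint subsets of $[m,3m]$. Apply Lemma~\ref{lemma_power_sums} with $y_j=\lambda_j^b$. For some $i$, the constant terms of both $L[1]$ and $L'[1]$ have valuation less than $3m$. So $a<6m$.

The coefficient of $\xi^\gamma$ in $\Sigma_i$ has valuation at least $2|\gamma|-v(\gamma!)\ge|\gamma|$. By \eqref{eq_sigma}, some coefficient of some $\Sigma_i$ has valuation exactly $a$, and none has smaller valuation. This coefficient has $|\gamma|\le a<6m$, so it belongs to our list. Thus the output has level $a$, and it is $(s-2)$-coherent by \eqref{eq_coherent}.
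\end{proof}

\subsection*{An equivariant polynomial without zeros}

For $D\ge16$, write $\ell(D)=\log D\,(\log\log D)^{11}$.

\begin{corollary}\label{cor_Phi}
For every $D\ge16$ there is a homogeneous covariant $\Phi_D$, of degree $O(\ell(D))$, with the following property. Its value at every $6$-coherent signal of size $D$ and level $0$ lies in $p^a(I+pM_3(\OO))$, for some $a$ with $0\le a=O(\ell(D))$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lemma_compression} with $s=6$ and $m=m_1=O(\log D)$. The output has size $O(m_1^{10})$. Apply the lemma again with $s=4$ and $m=m_2=O(\log\log D)$. The composition has degree $O(m_1m_2)$. By homogeneity, its output is a $2$-coherent signal of level $O(m_1m_2)$ and size $D'=O(m_2^{10})$.

On signals of size $D'$, consider the covariant
\[ \sum_{j=1}^{D'}\lambda_j^{(q-1)(D'-j+1)-1}\prod_{i<j}\big(\lambda_j^{q-1}-\lambda_i^{q-1}\big)\,M_j. \]
It is homogeneous of degree $(q-1)D'$. Evaluate it modulo $p$ at a $2$-coherent signal of level $0$. The $j$-th term vanishes unless $j$ is the first index for which $\lambda_j$ is a unit. For that index it equals $\lambda_j^{-1}M_j\equiv I$.

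Let $\Phi_D$ be the composition of the three maps. Its degree and the valuation of its value are both $O(m_1m_2D')=O(\ell(D))$.
\end{proof}

\section{Proof of Theorems \ref{thm_main}, \ref{thm_fibers}}\label{sec_proofs}

We use $\GG$, $G_n$, $N$ and $\delta$ from Definition~\ref{def_G} and the paragraphs after it.

\subsection{Proof of the Main Result}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Divide $3D$ vector variables into triples $\XX_1,\ldots,\XX_D$. Let $f$ be the first column of
\[ \Phi_D\Big(\big(\lambda(\XX_j),M(\XX_j)\big)_{j=1}^D\Big). \]
By \eqref{eq_lagrange}, $f$ is a dot-cross expression. The polynomials $\lambda$ and $M$ are fixed, and $\Phi_D$ has integer coefficients and degree $O(\ell(D))$. So $f$ has complexity $O(\ell(D))$.

Suppose that all the triples lie in $\Lambda^3$, and that at least one is active. By Proposition~\ref{prop_detector}, the input of $\Phi_D$ is a $6$-coherent signal of level $0$. By Corollary~\ref{cor_Phi}, we have $v(f)<k$ for an integer $k=O(\ell(D))$ that does not depend on the triples.

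Let $w\in F_{3D}$ and $\kappa$ be given by Proposition~\ref{prop_expression_to_word} for this $f$ and $k$. There is a constant $C$ with $v(\kappa)+k\le C\ell(D)$. Whenever some triple is active, the value of $w$ is not congruent to $I$ modulo $p^{v(\kappa)+k}$. The Haar measure of $\GG$ projects to the uniform measure of $G_n$. So for $n\ge C\ell(D)$,
\[ \mu_w^{G_n}(1)\le\mathbb P(\text{no triple is active})=(1-\delta)^D\le\exp(-\delta D). \]

For the last statement, take $D=\lfloor\exp(n/(\log n)^{23/2})\rfloor$. Then $\ell(D)\le n/\sqrt{\log n}$, so the first statement applies for large $n$. Since $\log|G_n|=\Theta(n)$, we also have $\log(\delta D)\ge\log|G_n|/(\log\log|G_n|)^{12}$ for large $n$.
\end{proof}

\subsection{Arbitrary Fibers}

Here the compression lemma is not needed. We build a word whose value reveals the number of active triples.

\begin{proof}[Proof of Theorem~\ref{thm_fibers}]
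Let $m\ge1$, $k=2m$ and $D=p^m-1$. Take $D+1$ triples $\XX_1,\ldots,\XX_{D+1}$ in $\Lambda^3$. Let $u_j$ be the first column of $M(\XX_j)$, and put $\rho_j=\langle u_j,u_j\rangle$. Modulo $p^6$, the number $\rho_j$ is $1$ if $\XX_j$ is active, and $0$ otherwise.

By the Chinese remainder theorem, there is $\eta\in\Z[T]$ of degree less than $2k$ with $\eta\equiv0\pmod{T^k}$ and $\eta\equiv1\pmod{(T-1)^k}$. Put
\[ \zeta(T)=\sum_{i<k}\binom{-1/2}{i}(T-1)^i,\qquad
f=\Big(\sum_{j=1}^D\eta(\rho_j)\Big)\,\eta(\rho_{D+1})\,\zeta(\rho_{D+1})\,u_{D+1}. \]
Since $\binom{-1/2}{i}\in4^{-i}\Z$, the dot-cross expression $f$ has complexity $O(m)$.

Let $S$ be the number of active triples among $\XX_1,\ldots,\XX_D$. The first factor of $f$ is congruent to $S$ modulo $p^k$. If $\XX_{D+1}$ is active, then $\zeta(\rho_{D+1})\equiv\rho_{D+1}^{-1/2}\pmod{p^k}$. If it is not, then $v(\eta(\rho_{D+1}))\ge6k$ and $v(\zeta(\rho_{D+1}))\ge-2k$. In both cases $f\in\OO^3$, and modulo $p^k$,
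\[ \langle f,f\rangle\equiv\begin{cases}S^2&\text{if $\XX_{D+1}$ is active},\\ 0&\text{otherwise}.\end{cases} \]
We have $0\le S^2\le D^2<p^k$. So $\langle f,f\rangle\equiv D^2\pmod{p^k}$ if and only if all $D+1$ triples are active.

Let $w$ and $\kappa$ be given by Proposition~\ref{prop_expression_to_word}, so that $v(\kappa)+k=O(m)$. For $n\ge v(\kappa)+k$, the value of $w$ in $G_n$ determines $f$ modulo $p^k$. Let $g\in G_n$ be the value of $w$ at some tuple all of whose triples are active. Every tuple with the value $g$ then consists of active triples, so
\[ 0<\mu_w^{G_n}(g)\le\delta^{D+1}=\delta^{p^m}. \]
For large $n$ we may take $m=\lfloor cn\rfloor$, with a constant $c>0$. The theorem follows, since $\delta<1$ and $|G_n|\le p^{63n}$.
\end{proof}

\section{Groups of Exponent $p$}\label{sec_exponent_p}

In this section we prove Theorem~\ref{thm_exponent_p}. The idea is that each layer of a central series can carry a norm form. A layer contributes a bounded power of $p$ to the order of the group, while a norm form of degree $d$ imposes $d$ conditions.

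Consider the following $3\times3$ matrices over $\F_p$:
\[ A=E_{11},\qquad B=E_{12}+E_{21}+E_{23},\qquad Z=AB-BA=E_{12}-E_{21}. \]
For $d\ge3$, put $T_d=\ad_Z^{\,d-3}\big([[Z,A],[Z,B]]\big)$, where the brackets are Lie brackets.

\begin{lemma}\label{lemma_T}
For every prime $p$ and every $d\ge3$, we have $T_d\ne0$.
\end{lemma}

\begin{proof}
We compute $[Z,A]=-E_{12}-E_{21}$ and $[Z,B]=2E_{11}-2E_{22}+E_{13}$. So $T_3e_3=-e_2$. Since $Ze_3=0$, we get $T_de_3=-Z^{d-3}e_2$. This is non-zero, because $Z$ acts invertibly on the span of $e_1,e_2$.
\end{proof}

Fix $k\ge2$, and work over $\F_p[t]/(t^{6k-1})$. Let $H$ be the group of matrices
\[ x=I+t\,\big(a(x)A+b(x)B\big)+\sum_{i=2}^{6k-2}t^iP_i, \]
where $a(x),b(x)\in\F_p$, and each $P_i\in M_3(\F_p)$ has zero third row. Its order is $p^{2+6(6k-3)}=p^{36k-16}$. Group commutators satisfy
\begin{equation}\label{eq_commutator}
\big[I+t^iP+O(t^{i+1}),\ I+t^jQ+O(t^{j+1})\big]=I+t^{i+j}(PQ-QP)+O(t^{i+j+1}).
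\end{equation}
So $H$ has class at most $6k-2$. If $p>6k-2$, then $x^p=I+(x-I)^p=I$ for all $x\in H$.

For $x,y\in H$, put $\Delta(x,y)=a(x)b(y)-b(x)a(y)$.

\begin{proposition}\label{prop_norm_word}
For every $d$ with $2k\le d\le3k-1$, there is a word $w_d(x_1,y_1,\ldots,x_d,y_d)$ whose values on $H$ satisfy:
\begin{enumerate}
\item if $\Delta(x_j,y_j)=0$ for all $j$, then $w_d=I$;
\item otherwise, $w_d-I$ is divisible by $t^{2d}$ and not by $t^{2d+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\Delta_j=\Delta(x_j,y_j)$ and $z_j=[x_j,y_j]$. By \eqref{eq_commutator}, $z_j=I+t^2\Delta_jZ+O(t^3)$. For indices $j_1,\ldots,j_d$, not necessarily distinct, define the commutator
\[ c_{j_1\ldots j_d}=\Big[z_{j_d},\ldots\Big[z_{j_4},\big[[z_{j_1},x_{j_3}],[z_{j_2},y_{j_3}]\big]\Big]\ldots\Big]. \]
The expression $[[Z,X],[Z,Y]]$ is bilinear and alternating in $X,Y$. So \eqref{eq_commutator} gives
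\[ c_{j_1\ldots j_d}=I+t^{2d}\,\Delta_{j_1}\cdots\Delta_{j_d}\,T_d+O(t^{2d+1}). \]

Let $\mathcal N$ be the norm from $\F_{p^d}$ to $\F_p$, written in a basis. It is a form of degree $d$ in $d$ variables, whose only zero in $\F_p^d$ is the origin. Let $w_d$ be the product, over the monomials of $\mathcal N$, of the corresponding commutators, each raised to an integer representing its coefficient. Then
\[ w_d=I+t^{2d}\,\mathcal N(\Delta_1,\ldots,\Delta_d)\,T_d+O(t^{2d+1}). \]
As $2d\le6k-2$, the second claim follows from Lemma~\ref{lemma_T}.

If all the $\Delta_j$ vanish, then $z_j\equiv I\pmod{t^3}$ for all $j$. By \eqref{eq_commutator}, each $c_{j_1\ldots j_d}$ is then congruent to $I$ modulo $t^{3(d-1)+2}$. Since $3d-1\ge6k-1$, it equals $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_exponent_p}]
(1) Let $w=w_{2k}w_{2k+1}\cdots w_{3k-1}$, where the factors use disjoint sets of letters. By Proposition~\ref{prop_norm_word}, the non-trivial factors differ from $I$ in distinct lowest powers of $t$, so they cannot cancel. Hence $w=I$ if and only if $\Delta$ vanishes on every pair of letters.

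There are $\sum_{d=2k}^{3k-1}d=k(5k-1)/2$ pairs. For each of them independently, $\Delta$ is the determinant of a uniform $2\times2$ matrix over $\F_p$. It vanishes with probability
\[ p^{-1}+p^{-2}-p^{-3}\le\tfrac54\,p^{-1}\le p^{-2/3}. \]
This proves the formula and the bound. Finally, $k(5k-1)/3>36k-16$ for $k\ge22$.

(2) The class of $G$ is less than $p$. By the Lazard correspondence \cite{Laz54}, $G$ is a nilpotent Lie algebra of dimension $N$ over $\F_p$ with the Campbell--Hausdorff product, and $w$ is given by a Lie polynomial. Choose a basis adapted to the lower central series, so that brackets of length greater than $i$ have zero $i$-th coordinate. The $i$-th coordinate of $w$ is then a polynomial of degree at most $i$, without constant term.

Warning's second theorem \cite{War35} states that if polynomials over $\F_p$ whose degrees sum to $d$ have a common zero, then their common zeros have density at least $p^{-d}$. Here $d\le N(N+1)/2$.
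\end{proof}

\appendix

\section{Open Questions}\label{sec_open}

\begin{enumerate}
\item Theorem~\ref{thm_main} is weaker than Theorem~\ref{thm_fibers} by a power of $\log\log|G|$ in the second exponent. Is there $\varepsilon>0$ such that $\mu_w^G(1)\le\exp(-|G|^\varepsilon)$ for infinitely many $p$-groups $G$ and suitable words $w$?
\item Conjecture~\ref{conj_amit} holds in class $2$. By Theorem~\ref{thm_exponent_p}, it fails for some group of class at most $130$, and we did not try to optimize this number. What is the least class of a counterexample?
\item Does the conjecture hold for all metabelian $p$-groups? Example~\ref{ex_wreath} covers the split extensions of one abelian group by another.
\end{enumerate}

\section{Glossary}

\begin{center}
\begin{tabular}{||c|c|c||}
\hline
Notation & Description & Comments\\
\hline\hline
$\mu_w^G$ & The $w$-measure on $G$ & \\
$K,\OO,v$ & Unramified extension of $\Q_p$, integers, valuation & Degree $7$\\
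$q$ & $p^7$ & Size of the residue field\\
$\widehat X$ & The matrix of $Y\mapsto X\times Y$ & \\
$\Lambda,\lambda,M$ & The lattice and the detector & Proposition~\ref{prop_detector}\\
$\GG,G_n$ & $\exp p^N\widehat\Lambda$ and its reduction modulo $p^n$ & Definition~\ref{def_G}\\
$\delta$ & The probability that a triple is active & $0<\delta<1$\\
$\ell(D)$ & $\log D\,(\log\log D)^{11}$ & \\
$\Phi_D$ & The covariant without zeros & Corollary~\ref{cor_Phi}\\
\hline
\end{tabular}
\end{center}

\end{document}
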